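\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\id}{\mathrm{id}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title{\bf Monotone schemes for Hamilton-Jacobi equations\\ beyond the rate one half: the exponent $2/3$,\\ its optimality, and traffic on a junction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For first order Hamilton-Jacobi equations with non-convex Hamiltonians and Lipschitz data, the reference error estimate on a grid of mesh $h$ is the bound $O(h^{1/2})$ of Crandall and Lions. We construct explicit monotone schemes with error $O(h^{2/3})$ in any dimension, for Hamiltonians that are differences of convex functions of the gradient. For smooth Hamiltonians, the exponent $2/3-\varepsilon$ is reached with two-point steps, at essentially the cost of the Lax-Friedrichs scheme. We then prove that $2/3$ is optimal: for $H(p)=p_1p_2$, no translation invariant monotone scheme with time steps $O(h^{2/3})$ does better, whatever its stencil and however it changes from step to step. Finally we obtain the rate $2/3$ on a junction, for traffic models whose fundamental diagrams need not be concave.
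\end{abstract}

\noindent{\small\textbf{Keywords:} Hamilton-Jacobi equations, monotone schemes, error estimates, lower bounds, junctions, traffic.\\
\textbf{MSC Classification:} 65M15, 65M06, 35F21, 49L25, 90B20.}

\section{Introduction}

This paper determines how fast a monotone scheme can converge to the viscosity solution of a non-convex Hamilton-Jacobi (HJ) equation. Costeseque, Lebacque and Monneau \cite{CLM} proved the convergence of a Godunov type scheme on a junction and left its rate open. The benchmark for such questions is the rate $1/2$ of Crandall and Lions \cite{CL}, which is sharp for the classical schemes. We show that it is not the limit for monotone schemes, and we find the limit. The junction and its traffic interpretation are treated in Section \ref{s:junction}.

\subsection{Setting of the PDE problem}

\textbf{HJ equation in the whole space.} Given $T>0$, we consider
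\begin{equation}\label{HJ}
u_t+H(x,Du)=0\quad\text{in }(0,T)\times\R^d,\qquad u(0,\cdot)=u_0 .
\end{equation}
We always assume (A0), together with (A1) or (A2).

\step{(A0) Initial data.} The function $u_0$ is globally Lipschitz continuous.

\step{(A1) Differences of convex functions.} $H=H_1-H_2$, where each $H_i$ is convex in $p$, is $\Lambda$-Lipschitz in $x$ and in $p$, and satisfies $|H_i(x,0)|\le\Lambda$.

\step{(A2) Sums of ridge functions.} $H(x,p)=\sum_{k\in\cK}g_k(x,k\cdot p)$, where $\cK\subset\Z^d\setminus\{0\}$ is finite and $g_k\in C^2(\R^d\times\R)$. The values $g_k(x,0)$ and the first and second derivatives of $g_k$ are bounded in norm by a constant $\kappa>0$.

\smallskip
In both cases \eqref{HJ} has a unique viscosity solution $u$. It is Lipschitz continuous, with constant $L=\mathrm{Lip}(u_0)+T\,\mathrm{Lip}_x(H)$ in space.

\begin{rem}\label{rem:range}
If $u$ is known to satisfy $|Du|\le L_0$, only the values of $H$ for $|p|\le L_0$ matter. So the global bounds in $p$ are harmless: one can replace $H_i$ by $\min_{|q|\le L_0}\{H_i(x,q)+\Lambda|p-q|\}$. In this sense (A1) covers smooth Hamiltonians, convex and concave ones, and those of differential games with separated dynamics. Likewise (A2) covers all smooth Hamiltonians if $d=1$, and quadratic forms in $p$ with smooth bounded coefficients for any $d$.
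\end{rem}

\noindent\textbf{HJ equation on a junction.} Let $J$ be the union of half-lines $J_\alpha=[0,+\infty)e_\alpha$, $\alpha=1,\dots,N$, glued at $0$. It carries the geodesic distance $\mathrm{dist}$, and $J_\alpha^*=J_\alpha\setminus\{0\}$. We assume:

\step{(A3) Quasi-convex Hamiltonians.} Each $H_\alpha\in C^2(\R)$ has exactly one critical point $p_0^\alpha$. Moreover $H_\alpha''(p_0^\alpha)>0$ and $\liminf_{|p|\to\infty}H_\alpha''(p)>0$.

\smallskip
Set $A_\alpha=\min H_\alpha$ and $H_\alpha^-(p)=H_\alpha(\min\{p,p_0^\alpha\})$. For $\lambda\ge A_\alpha$, let $\pi_\alpha^-(\lambda)\le\pi_\alpha^+(\lambda)$ be the roots of $H_\alpha=\lambda$. Given a flux limiter $A\ge\max_\alpha A_\alpha$, we consider
\begin{equation}\label{HJJ}
\begin{cases}
u_t+H_\alpha(u^\alpha_x)=0&\text{on }(0,T)\times J_\alpha^*,\\
u_t+\max\{A,\ \max_\beta H_\beta^-(u^\beta_x)\}=0&\text{on }(0,T)\times\{0\},
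\end{cases}
\qquad u(0,\cdot)=u_0 ,
\end{equation}
where $u^\alpha$ is the restriction of $u$ to $J_\alpha$. Test functions are continuous on $J$ and $C^1$ on each closed branch. The case $A=\max_\alpha A_\alpha$ is the problem of \cite{IMZ,CLM}.

By \cite{IM}, problem \eqref{HJJ} has a unique viscosity solution with at most linear growth. It is Lipschitz continuous, because $u_0\pm Ct$ are barriers and the $H_\alpha$ are coercive. We again write $L$ for its Lipschitz constant in space.

\subsection{Presentation of the schemes}

Let $0<h\le\tau\le1$. All our schemes have the form
\begin{equation}\label{NS}
U^{n+1}=Q^hP^hU^n,\qquad U^0=u_0\ \text{ on the grid},
\end{equation}
where $U^n$ approximates $u(n\tau,\cdot)$. The operator $P^h$ takes minima and $Q^h$ takes maxima. Both preserve order and commute with the addition of constants. In the whole space the grid is $h\Z^d$.

\step{Scheme I (wide stencil).} Assume (A1). Let $G_i=H_i+\frac12|p|^2$, let $\cL_i(x,\cdot)$ be the Legendre transform of $G_i(x,\cdot)$, and let $R=L+\Lambda+\sqrt d$. With $z\in h\Z^d$ and $|z|\le R\tau$, we set
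\[
P^hU(x)=\min_z\Big\{U(x-z)+\tau\cL_1\Big(x,\frac z\tau\Big)\Big\},\qquad
Q^hU(x)=\max_z\Big\{U(x+z)-\tau\cL_2\Big(x,\frac z\tau\Big)\Big\}.
\]

\step{Scheme II (two-point steps).} Assume (A2). Let $g_{1,k}(x,r)=g_k(x,r)+\kappa r^2$ and $g_{2,k}(x,r)=\kappa r^2$, and let $\ell_{i,k}(x,\cdot)$ be their Legendre transforms in $r$. Put
\[
\mu=\kappa\big(1+2L\max_{\cK}|k|\big),\qquad m=\lceil\mu\tau/h\rceil,\qquad v_j=(2j-m)h/\tau\quad(0\le j\le m),
\]
\[
q_{i,k,j}(x)=\frac{\tau}{2h}\big[\ell_{i,k}(x,v_j)-\ell_{i,k}(x,v_{j-1})\big],\qquad
c_{i,k}(x)=\frac{\tau}{2m}\big[\ell_{i,k}(x,v_0)+\ell_{i,k}(x,v_m)\big].
\]
Then $P^h$ is the composition, over $k\in\cK$ and $j=1,\dots,m$ in any order, of the elementary steps
\begin{equation}\label{elem}
U\longmapsto\min\big\{U(x-hk)+hq_{1,k,j}(x),\ U(x+hk)-hq_{1,k,j}(x)\big\}+c_{1,k}(x).
\end{equation}
Similarly $Q^h$ is the composition of the steps
\[
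U\longmapsto\max\big\{U(x+hk)-hq_{2,k,j}(x),\ U(x-hk)+hq_{2,k,j}(x)\big\}-c_{2,k}(x).
\]
Up to the source term, \eqref{elem} is the Lax-Friedrichs step at Courant number one for the Hamiltonian $|k\cdot p-q_{1,k,j}|$. There are $O(1/h)$ elementary steps per unit time. Scheme II is thus an explicit monotone scheme with a fixed stencil and a time step proportional to $h$. Its only unusual feature is that its coefficients vary in time, with period $\tau$.

\step{Scheme III (junction).} Assume (A3). Fix $\theta\in C^2(\R)$ such that
\begin{equation}\label{theta}
\theta'>0,\qquad(\theta\circ H_\alpha)''\ge1,\qquad(\theta\circ H_\alpha)''+H_\alpha''\ge1\qquad\text{for all }\alpha .
\end{equation}
One can take $\theta(\lambda)=Me^{K\lambda}$. Indeed $K(H_\alpha')^2+H_\alpha''$ has a positive lower bound for $K$ large, and $H_\alpha''$ is bounded below, so \eqref{theta} holds for $M$ large.

For $y=be_\beta$, $x=ae_\alpha$ and an increasing function $\Theta$, set
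\begin{equation}\label{kernel}
\begin{aligned}
D^0_\Theta(y,x)&=\max_{\lambda\ge A}\big\{a\pi^+_\alpha(\lambda)-b\pi^-_\beta(\lambda)-\Theta(\lambda)\big\},\\
D^\alpha_\Theta(y,x)&=\max_{p\in\R}\big\{p(a-b)-\Theta(H_\alpha(p))\big\}\qquad(\text{if }\beta=\alpha).
\end{aligned}
\end{equation}
Let $D_\Theta=\min\{D^0_\Theta,D^\alpha_\Theta\}$ if $x,y\in J^*_\alpha$, and $D_\Theta=D^0_\Theta$ otherwise. We write $D_0$, $D_1$ for the kernels of $\Theta_0=\tau\theta$ and $\Theta_1=\tau(\theta+\id)$. Let $A_*=\min_\alpha A_\alpha$, fix $\lambda_1\ge A$ with $\pm\pi^\pm_\alpha(\lambda_1)\ge L+1$ for all $\alpha$, and put $R=2\theta(\lambda_1)-2\theta(A_*)+\lambda_1-A_*$.

We take $\tau=h^{2/3}$. The grid contains $0$. Its spacing is $\tau^2$ up to distance $(R+1)\tau$ from $0$, and $h$ beyond; this adds only $O(h^{-2/3})$ nodes. For grid points with $\mathrm{dist}(x,y)\le(R+1)\tau$, we set
\[
P^hU(x)=\min_y\{U(y)+D_1(y,x)\},\qquad Q^hU(y)=\max_x\{U(x)-D_0(y,x)\}.
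\]

\subsection{Main results}

\begin{theo}[\textbf{Error estimate}]\label{th:upper}
Assume (A0). Let $(U^n)$ be given by Scheme I under (A1), or by Scheme II under (A2). There is a constant $C$, independent of $h$ and $\tau$, such that
\[
\sup_{n\tau\le T}\ \sup_{x\in h\Z^d}|U^n(x)-u(n\tau,x)|\le C\Big(\tau+\frac{h^2}{\tau^2}\Big).
\]
For $\tau=h^{2/3}$ the error is at most $2Ch^{2/3}$. For Scheme II, $C$ grows at most polynomially with $\max_\cK|k|$.
\end{theo}

\begin{cor}[\textbf{Smooth Hamiltonians}]\label{cor:smooth}
Let $H$ be $C^\infty$, with all derivatives of order $\ge0$ bounded on each set $\R^d\times\{|p|\le r\}$. Let $u$ be a Lipschitz viscosity solution of \eqref{HJ}. For every $\varepsilon>0$, a monotone scheme made of $O(h^{-1-\varepsilon})$ two-point steps on $h\Z^d$ approximates $u$ on $[0,T]$ with error $O(h^{2/3-\varepsilon})$.
\end{cor}

To reach an accuracy $\delta$, the estimate of \cite{CL} requires of the order of $\delta^{-2(d+1)}$ operations per unit volume. Once the coefficients are tabulated, Scheme I needs $O(\delta^{-2d-1})$ operations and Scheme II needs $O(\delta^{-3(d+1)/2})$. The last exponent holds, up to an arbitrarily small loss, for every smooth Hamiltonian.

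Our second result is the matching lower bound. It holds for a wide class of schemes.

\begin{defi}\label{def:mono}
Let $X$ be the set of functions $U$ on $h\Z^2$ with $|U(x+he_i)-U(x)|\le h$ for $i=1,2$ and all $x$. A \emph{monotone scheme} on $[0,T]$ consists of times $0=t_0<\dots<t_{n_*}=T$ and maps $S_n:X\to X$ which preserve order and commute with grid translations and with the addition of constants. Its solutions are given by $U^0=u_0$ and $U^{n+1}=S_nU^n$.
\end{defi}

No locality, smoothness or consistency is required, and $S_n$ may depend on $n$ and $h$ in any way.

\begin{theo}[\textbf{Optimality of the exponent $2/3$}]\label{th:lower}
Let $d=2$, $H(p)=p_1p_2$, $T>0$ and $\nu\ge1$. There are $c,h_0>0$, depending only on $T$ and $\nu$, with the following property. For $h\le h_0$ and every monotone scheme with $t_{n+1}-t_n\le\nu h^{2/3}$, at least one of the initial data
\begin{equation}\label{data}
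p_1x_1+p_2x_2,\qquad|x_1|+p_2x_2,\qquad p_1x_1+|x_2|\qquad(p\in[-1,1]^2)
\end{equation}
gives $\ \sup_{n,x}|U^n(x)-u(t_n,x)|\ge c\,h^{2/3}$.
\end{theo}

The same bound follows in any dimension $d\ge2$, by taking data independent of $x_3,\dots,x_d$. Some restriction on the time step is necessary, since one step of exact evolution has error $O(h)$. As $4p_1p_2=(p_1+p_2)^2-(p_1-p_2)^2$, Scheme II with $\cK=\{(1,1),(1,-1)\}$ attains the lower bound.

\begin{theo}[\textbf{Error estimate on a junction}]\label{th:junction}
Assume (A0) and (A3). Let $u$ solve \eqref{HJJ} and let $(U^n)$ be given by Scheme III. There is a constant $C$, independent of $h$, such that $|U^n(x)-u(n\tau,x)|\le Ch^{2/3}$ at all grid points and for all $n\tau\le T$.
\end{theo}

On a bounded part of $J$, Scheme III uses $O(h^{-4/3})$ operations per step and $O(h^{-2/3})$ steps. Its total cost $O(h^{-2})$ is that of the scheme of \cite{CLM}.

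\begin{rem}
We do not claim that $2/3$ is optimal in one dimension, on a junction, or among non-monotone schemes. We also do not improve on \cite{CL} for Hamiltonians that are merely Lipschitz in $p$.
\end{rem}

\subsection{Brief review of the literature}

\textbf{Rates of convergence.} The rate $1/2$ of \cite{CL} cannot be improved for a fixed linear monotone scheme other than a pure shift; see \cite{TT} for the conservation law version. Better estimates are available for convex Hamiltonians: see \cite{LT,BC1} for integral norms and \cite{FF} for semi-Lagrangian schemes. Filtered high order schemes retain the rate $1/2$ \cite{BFS}, and a recent convergence criterion for non-monotone schemes is given in \cite{BC2}. For general smooth non-convex Hamiltonians in dimension $d\ge2$, we know of no earlier scheme of comparable cost with a proved rate above $1/2$. We know of no earlier lower bound for the class of Definition \ref{def:mono} either.

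\smallskip
\noindent\textbf{Schemes on junctions.} For finite difference schemes of the type of \cite{CLM}, Guerand and Koumaiha \cite{GK} proved the rate $1/2$ when $A>\max_\alpha A_\alpha$, and $2/5$ otherwise. Morfe \cite{M} proved the rate $1/6$ for Kirchhoff conditions and general Hamiltonians. A semi-Lagrangian scheme for convex Hamiltonians is studied in \cite{CFF}.

\smallskip
\noindent\textbf{Origin of the methods.} Alternating minima and maxima is classical in differential games \cite{P,S}. First order accuracy of this time discretization is known for separated dynamics; see for instance \cite{IK}. For $H=H(p)$ it also follows from the estimates of Lions and Souganidis \cite{LS} for differences of convex functions. Grid versions of the Hopf-Lax operator are standard in the convex case \cite{AGL,FF}. Removing numerical viscosity by varying the scheme in time is reminiscent of Glimm's method \cite{G}.

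The new point in Theorem \ref{th:upper} is that the grid costs only $h^2/\tau$ per period, although neither $u$ nor $U^n$ is semiconcave. On the junction, the kernels \eqref{kernel} are the minimal actions of \cite{IMZ}, written in the dual form used for the vertex test function of \cite{IM}. Convexifying the Hamiltonians by a common function $\theta$ also comes from \cite{IM}.

\subsection{Organization of the paper}

Section \ref{s:upper} proves Theorem \ref{th:upper} and Corollary \ref{cor:smooth}. Section \ref{s:lower}, which is independent of it, proves Theorem \ref{th:lower}. Section \ref{s:junction} proves Theorem \ref{th:junction} and applies it to traffic. The letter $C$ denotes constants independent of $h$ and $\tau$.

\section{Error estimate in the whole space}\label{s:upper}

\subsection{Barriers}

We write $u^n=u(n\tau,\cdot)$. The following lemma will also be used on the junction.

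\begin{lem}[\textbf{Barriers}]\label{lem:bar}
Suppose that functions $\overline w^n$, $\underline w^n$ and constants $C_0,\eta\ge0$ satisfy on the grid, for all times in $[0,T]$,
\begin{gather}
|\overline w^n-u^n|,\ |\underline w^n-u^n|,\ |u^{n+1}-u^n|\le C_0\tau,\qquad P^hu^n,\ Q^hu^n\ge u^n-C_0\tau,\label{bar1}\\
Q^hP^h\overline w^n\le\overline w^{n+1}+\eta,\qquad P^hQ^h\underline w^n\ge\underline w^{n+1}-\eta.\label{bar2}
\end{gather}
Then the solution of \eqref{NS} satisfies $|U^n-u^n|\le5C_0\tau+n\eta$.
\end{lem}

\begin{proof}
By induction $U^n\le\overline w^n+C_0\tau+n\eta$, which gives the upper bound. The sequence $V^n=P^hU^n$ satisfies $V^{n+1}=P^hQ^hV^n$ and $V^0\ge\underline w^0-2C_0\tau$. Hence
\[
V^n\ge\underline w^n-2C_0\tau-n\eta\ge u^n-3C_0\tau-n\eta .
\]
Applying $Q^h$ gives $U^{n+1}\ge u^{n+1}-5C_0\tau-n\eta$.
\end{proof}

\subsection{Hopf-Lax operators with frozen coefficients}

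Under (A2) we set $G_i(x,p)=\sum_kg_{i,k}(x,k\cdot p)$, and we let $\cL_i$ be its Legendre transform in $p$, which may take the value $+\infty$. For both schemes we then have $H=G_1-G_2$, where $G_i$ is convex in $p$ and Lipschitz in $x$, uniformly in $p$. For $\xi\in\R^d$ and Lipschitz $\phi$, let
\[
P_\xi\phi(x)=\inf_v\{\phi(x-\tau v)+\tau\cL_1(\xi,v)\},\qquad Q_\xi\phi(x)=\sup_v\{\phi(x+\tau v)-\tau\cL_2(\xi,v)\}.
\]
These operators preserve Lipschitz constants, and they change an $L$-Lipschitz function by at most $C\tau$. Moreover
\begin{equation}\label{freeze}
|P_\xi\phi-P_{\xi'}\phi|+|Q_\xi\phi-Q_{\xi'}\phi|\le C\tau|\xi-\xi'| .
\end{equation}

\begin{lem}[\textbf{One period of exact splitting}]\label{lem:split}
For all $\xi,y\in\R^d$,
\[
Q_\xi P_\xi u^n(y)-C\tau(\tau+|y-\xi|)\le u^{n+1}(y)\le P_\xi Q_\xi u^n(y)+C\tau(\tau+|y-\xi|).
\]
\end{lem}

\begin{proof}
Fix $b$ with $\cL_2(\xi,b)<\infty$. By the Hopf-Lax formula,
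\[
w(s,z)=\inf_v\{u^n(z+sb-sv)+s\cL_1(\xi,v)\}-s\cL_2(\xi,b)
\]
is a viscosity solution of $w_s+G_1(\xi,Dw)=b\cdot Dw-\cL_2(\xi,b)$, with $w(0,\cdot)=u^n$. The right-hand side is at most $G_2(\xi,Dw)$, so $w_s+H(\xi,Dw)\le0$.

Consider the cone $|z-y|\le\mathrm{Lip}_p(H)(\tau-s)$, $0\le s\le\tau$. In this cone, $w-Cs(\tau+|y-\xi|)$ is a subsolution of the equation in \eqref{HJ}. By the comparison principle in cones \cite[Chapter III]{BCD}, a continuous subsolution lying below a continuous supersolution on the base of such a cone stays below it in the cone. Therefore
\[
w(\tau,y)\le u^{n+1}(y)+C\tau(\tau+|y-\xi|),
\]
with $C$ independent of $b$. The supremum over $b$ gives the first inequality. The second is obtained by exchanging the roles of $G_1$ and $G_2$.
\end{proof}

We call $\phi$ \emph{$\tau$-semiconcave} if $\phi-|x|^2/(2\tau)$ is concave, and \emph{$\tau$-semiconvex} if $-\phi$ is $\tau$-semiconcave.

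\begin{lem}[\textbf{Accuracy of the grid operators}]\label{lem:grid}
For Schemes I and II, the values $P^hU(x)$ and $Q^hU(x)$ depend only on the values of $U$ within distance $C\tau$ of $x$. Let $\eta_0=C(\tau^2+h^2/\tau)$ with $C$ large enough. For every $L$-Lipschitz function $\phi$ and every $x\in h\Z^d$:
\begin{enumerate}
\item[(i)] $P^h\phi(x)\ge P_x\phi(x)-\eta_0$ and $Q^h\phi(x)\le Q_x\phi(x)+\eta_0$;
\item[(ii)] $P^h\phi(x)\le P_x\phi(x)+\eta_0$ if $\phi$ is $\tau$-semiconcave, and $Q^h\phi(x)\ge Q_x\phi(x)-\eta_0$ if $\phi$ is $\tau$-semiconvex.
\end{enumerate}
\end{lem}

\begin{proof}
Locality is clear from the definitions. We treat $P^h$; the proof for $Q^h$ is symmetric.

\step{Case 1: Scheme I.} Restricting the infimum to the stencil gives (i). For (ii), let $z^*$ minimize $f(z)=\phi(x-z)+\tau\cL_1(x,z/\tau)$ over $\R^d$. Then $z^*/\tau\in\partial_pG_1(x,p)$ for some $|p|\le L$, so $|z^*|\le(L+\Lambda)\tau$.

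Since $G_1-\frac12|p|^2$ is convex in $p$, the function $\cL_1-\frac12|v|^2$ is concave in $v$. Thus $f-|z|^2/\tau$ is concave. As $z^*$ is a minimum point, $f(z)\le f(z^*)+|z-z^*|^2/\tau$ for all $z$. The grid point nearest to $z^*$ belongs to the stencil, and (ii) follows.

\step{Case 2: Scheme II.} From $\partial_r^2g_{i,k}\ge\kappa$ we get
\[
0\le\partial_v^2\ell_{i,k}\le1/\kappa,\qquad|\nabla_x\ell_{i,k}|\le\kappa,\qquad|\nabla_x\partial_v\ell_{i,k}|\le1 .
\]
So the costs $\pm hq_{1,k,j}+c_{1,k}$ are $2h$-Lipschitz in $x$. Now $P^h\phi(x)$ is a minimum over paths of $O(\tau/h)$ elementary steps, and these paths stay within distance $C\tau$ of $x$. Freezing all costs at the point $x$ therefore changes $P^h\phi(x)$ by at most $C\tau^2$.

The frozen steps commute. We group those of one direction $k$, and drop the indices $1,k$. Their composition is
\[
\widehat P_k\phi(y)=\min_{\epsilon\in\{\pm1\}^m}\Big\{\phi\Big(y-hk\sum_j\epsilon_j\Big)+h\sum_j\epsilon_jq_j\Big\}+mc .
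\]
The $q_j$ increase with $j$. If $a$ of the signs are positive, the best choice is therefore $\epsilon_j=1$ for $j\le a$. The sums then telescope, and
\[
\widehat P_k\phi(y)=\min_{0\le a\le m}\{\phi(y-\tau v_ak)+\tau\ell(x,v_a)\}.
\]
Let $P_k$ be the same operator with $v_a$ replaced by an arbitrary $v\in\R$. The Legendre transform of a sum of finite convex functions is the inf-convolution of their transforms. Hence $P_x$ is the composition of the $P_k$. Since $\widehat P_k\ge P_k$, we obtain (i).

Let $\phi$ be $L$-Lipschitz and $\tau$-semiconcave. The optimal $v$ in $P_k\phi(y)$ satisfies $|\partial_v\ell(x,v)|\le L|k|$. Hence $|v|\le\mu$, and $v$ is within $h/\tau$ of some $v_a$. The function being minimized has second derivative at most $\tau(|k|^2+1/\kappa)$. Therefore
\[
\widehat P_k\phi\le P_k\phi+\tfrac12(|k|^2+1/\kappa)\,h^2/\tau .
\]
The function $P_k\phi$ is again $L$-Lipschitz and $\tau$-semiconcave. Iterating over $k\in\cK$ gives (ii).
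\end{proof}

\subsection{Proof of Theorem \ref{th:upper} and Corollary \ref{cor:smooth}}

\begin{proof}[Proof of Theorem \ref{th:upper}]
\step{Step 1: Choice of the barriers.} For Lipschitz $\phi$, set
\[
I_-\phi(x)=\inf_z\Big\{\phi(x-z)+\frac{|z|^2}{2\tau}\Big\},\qquad I_+\phi=-I_-(-\phi).
\]
We take $\overline w^n=I_-u^n$ and $\underline w^n=I_+u^n$. These functions are $L$-Lipschitz and lie within $L^2\tau/2$ of $u^n$. The first is $\tau$-semiconcave and the second is $\tau$-semiconvex. As $\eta_0\le C\tau$, Lemma \ref{lem:grid}(i) applied to $u^n$ gives the bound on $P^hu^n$ in \eqref{bar1}. Lemma \ref{lem:grid}(ii) applied to $\underline w^n$ gives the bound on $Q^hu^n$.

\step{Step 2: Proof of \eqref{bar2}.} Fix a grid point $\xi$. By Lemma \ref{lem:grid}(ii) and \eqref{freeze}, we have $P^h\overline w^n\le P_\xi\overline w^n+C\eta_0$ on the stencil of $Q^h$ at $\xi$. Lemma \ref{lem:grid}(i) then yields
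\[
Q^hP^h\overline w^n(\xi)\le Q_\xi P_\xi I_-u^n(\xi)+C\eta_0 .
\]
Two infima commute, and $\sup\inf\le\inf\sup$. Hence
\[
Q_\xi P_\xi I_-u^n\le I_-Q_\xi P_\xi u^n .
\]
Let $z$ be optimal in $I_-u^{n+1}(\xi)$, so that $|z|\le L\tau$. Lemma \ref{lem:split} at $y=\xi-z$ gives
\[
I_-Q_\xi P_\xi u^n(\xi)\le Q_\xi P_\xi u^n(\xi-z)+\frac{|z|^2}{2\tau}\le I_-u^{n+1}(\xi)+C\tau^2 .
\]
This proves the first inequality of \eqref{bar2} with $\eta=C\eta_0$. The second is symmetric. It uses $P_\xi Q_\xi I_+\ge I_+P_\xi Q_\xi$ and the other inequality of Lemma \ref{lem:split}.

\step{Step 3: Conclusion.} Lemma \ref{lem:bar} bounds the error by $C\tau+CT\eta_0/\tau\le C(\tau+h^2/\tau^2)$. For Scheme II, every constant above is bounded by a polynomial in $\mathrm{Lip}(u_0)$, $T$, $\kappa$, $1/\kappa$, $\#\cK$ and $\max_\cK|k|$.
\end{proof}

\begin{rem}
Any partial composition of the elementary steps of one period changes $u^n$ by $O(\tau)$. So the estimate for Scheme II also holds after each elementary step.
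\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
By Remark \ref{rem:range}, we may cut off $H$ for large $p$ and make it periodic in $p$. Then
\[
H(x,p)=\sum_{k\in\Z^d}\mathrm{Re}\big(a_k(x)e^{i\omega k\cdot p}\big)
\]
for some $\omega>0$, and the $C^2$ norms of the $a_k$ decay faster than any power of $|k|$. Let $H^K$ be the sum over $|k|\le K$. After adding the term $k=0$ to one of the others, $H^K$ satisfies (A2) with $\kappa$ independent of $K$. By comparison, its solution is within $C_sK^{-s}$ of $u$, for every $s$.

Apply Scheme II to $H^K$ with $\tau=h^{2/3}$. For some $b=b(d)$, it uses at most $CK^b/h$ elementary steps, and its error is at most $CK^bh^{2/3}+C_sK^{-s}$. Take $K=h^{-\varepsilon/b}$ and $s$ large.
\end{proof}

\section{Optimality of the exponent $2/3$}\label{s:lower}

The idea is as follows. The Legendre transform of a grid function is piecewise affine with integer slopes. If a monotone scheme were too accurate, its numerical Hamiltonian over some time window would nearly have the same structure, with few kinks in both coordinate directions. The Calder\'on-Zygmund theorem shows that such a function cannot be close to a large multiple of $p_1p_2$.

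\subsection{A discrete weak type estimate}

For $0<\sigma\le1/100$, let $\Gamma=\sigma\Z^2\cap[-\frac34,\frac34]^2$ and $\Gamma'=\Gamma\cap[-\frac14,\frac14]^2$. We write $\delta_iZ(p)=Z(p+\sigma e_i)-Z(p)$. Sums of differences run over the points where they are defined.

\begin{lem}[\textbf{Mixed differences}]\label{lem:CZ}
There is a universal constant $C$ such that, for all $Z:\Gamma\to\R$ and $\lambda>0$,
\[
\sigma^2\,\#\{p\in\Gamma':|\delta_1\delta_2Z(p)|\ge\lambda\sigma^2\}\le\frac{CE}{\lambda},\qquad E:=\sum|\delta_1^2Z|+\sum|\delta_2^2Z|+\max|Z| .
\]
\end{lem}

\begin{proof}
Let $\beta$ be the quadratic B-spline with integer knots and support $[-2,1]$. On $\Omega=[-\frac12,\frac12]^2$ define
\[
f(\xi)=\sum_{p\in\Gamma}Z(p)\,\beta\Big(\frac{\xi_1-p_1}\sigma\Big)\beta\Big(\frac{\xi_2-p_2}\sigma\Big).
\]
The derivative of a B-spline is a difference of two B-splines of lower degree. It follows that $\partial_1\partial_2f$ is the piecewise bilinear interpolant of $\sigma^{-2}\delta_1\delta_2Z$, and that $\|\partial_i^2f\|_{L^1(\Omega)}\le\sum|\delta_i^2Z|$. Also $|f|\le\max|Z|$. Interpolation on each line parallel to $e_i$ then gives $\|\partial_if\|_{L^1(\Omega)}\le CE$.

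Let $\chi$ be a smooth cut-off supported in $\Omega$ and equal to $1$ on $[-\frac38,\frac38]^2$. Then $\|\Delta(\chi f)\|_{L^1}\le CE$. Second order Riesz transforms are of weak type $(1,1)$ \cite[Chapters II and III]{St}, so
\[
\big|\{|\partial_1\partial_2(\chi f)|\ge\lambda/2\}\big|\le C\lambda^{-1}\|\Delta(\chi f)\|_{L^1}\le CE/\lambda .
\]
Suppose that $p\in\Gamma'$ and $|\delta_1\delta_2Z(p)|\ge\lambda\sigma^2$. In the cell $p+[0,\sigma]^2$, take the corner where $|\partial_1\partial_2f|$ is largest. On the square of side $\sigma/8$ at that corner, its bilinear weight is at least $49/64$. Hence $|\partial_1\partial_2f|\ge\lambda/2$ on that square. These squares have disjoint interiors, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:lower}}

\step{Step 0: Scaling.} We divide $x$, $t$ and $u$ by $h$. The equation and the data \eqref{data} are unchanged. The grid becomes $\Z^2$, the final time becomes $T/h$, and the time steps are at most $\rho:=\nu h^{-1/3}$. Set $\sigma=1/(3\rho)$.

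Suppose that all the errors for the data \eqref{data} are at most $M=\varepsilon\rho$. We shall reach a contradiction when $\varepsilon=\varepsilon(T,\nu)$ is small and $h$ is small enough; in particular we assume $M\ge1$ and $\sigma\le1/100$. This proves the theorem with $c=\varepsilon\nu$. Below, $C$ depends only on $T$ and $\nu$.

\step{Step 1: Linear data.} By the invariances of $S_n$, the numerical solution with datum $p\cdot x$ has the form $p\cdot x-W_n(p)$. The exact solution is $p\cdot x-t_np_1p_2$. Therefore
\begin{equation}\label{Wn}
|W_n(p)-t_np_1p_2|\le M .
\end{equation}

\step{Step 2: Data with a kink.} For the datum $|x_1|+p_2x_2$, the exact solution is $|x_1-p_2t|+p_2x_2$. The numerical solution has the form $V^n(x_1)+p_2x_2$, where $V^n$ depends on $p_2$. For $|p_1|<1$ set
\[
B_n(p)=\max_{j\in\Z}\{p_1j-V^n(j)\}.
\]
Since $\big|V^n(j)-|j-p_2t_n|\big|\le M$, we have
\begin{equation}\label{Bn}
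|B_n(p)-t_np_1p_2|\le M+1\le2M .
\end{equation}
As a function of $p_1$, $B_n$ is convex and piecewise affine, with \emph{integer slopes}. By \eqref{Bn} and convexity, its slope increases by at most $32M$ on $[-\frac34,\frac34]$. In particular it has at most $32M$ kinks there.

By definition, $U^n\ge p\cdot x-B_n(p)$. Applying $S_n$ and using monotonicity, we get
\[
B_{n+1}(p)\le B_n(p)+W_{n+1}(p)-W_n(p).
\]
Thus the defect $F_n=W_n-B_n$ is non-decreasing in $n$. It satisfies $F_0=0$, and $F_n\le3M$ by \eqref{Wn} and \eqref{Bn}. The data $p_1x_1+|x_2|$ give functions $\widetilde B_n$ and $\widetilde F_n=W_n-\widetilde B_n$ with the same properties in the variable $p_2$.

\step{Step 3: A window with small defect.} The time interval contains at least $T/(4h\rho)$ consecutive windows $[t_n,t_{n'}]$ whose lengths lie in $[\rho,2\rho]$. For such a window, put $f=F_{n'}-F_n\ge0$ and $\widetilde f=\widetilde F_{n'}-\widetilde F_n\ge0$. The sum of $\sum_\Gamma(f+\widetilde f)$ over all windows is at most $6M\,\#\Gamma\le C\varepsilon\rho^3$. Since $h\rho^3=\nu^3$, there is a window for which
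\begin{equation}\label{small}
\sum_\Gamma(f+\widetilde f)\le C\varepsilon h\rho^4\le C\varepsilon/\sigma .
\end{equation}
Fix it, and let $\ell=t_{n'}-t_n$ be its length. Then $\ell\sigma\in[\frac13,\frac23]$. Set
\begin{equation}\label{W}
W=W_{n'}-W_n=B_{n'}-B_n+f=\widetilde B_{n'}-\widetilde B_n+\widetilde f,\qquad Z=W-\ell p_1p_2 .
\end{equation}

\step{Step 4: Most mixed differences of $Z$ are small.} By \eqref{Wn}, $|Z|\le2M\le\varepsilon/\sigma$. On each of the $O(1/\sigma)$ horizontal lines of $\Gamma$, Step 2 gives $\sum|\delta_1^2B_n|\le32M\sigma$, and the same holds for $B_{n'}$. Since $\delta_1^2Z=\delta_1^2W$, we deduce from \eqref{small} and \eqref{W} that
\[
\sum|\delta_1^2Z|\le CM+4\sum_\Gamma f\le C\varepsilon/\sigma .
\]
In the same way $\sum|\delta_2^2Z|\le C\varepsilon/\sigma$. Lemma \ref{lem:CZ} with $\lambda=1/(6\sigma)$ shows that
\begin{equation}\label{mixed}
|\delta_1\delta_2Z(p)|<\sigma/6
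\end{equation}
for all $p\in\Gamma'$, with at most $C\varepsilon\sigma^{-2}$ exceptions.

\step{Step 5: Most slopes of $W$ are nearly integers.} Call $p\in\Gamma\cap[-\frac12,\frac12]^2$ \emph{good} if the following two conditions hold:
\begin{itemize}
\item neither $B_n(\cdot,p_2)$ nor $B_{n'}(\cdot,p_2)$ has a kink in $(p_1,p_1+\sigma)$;
\item $f\le\sigma/24$ at $p$ and at $p+\sigma e_1$.
\end{itemize}
At a good point, \eqref{W} shows that $\delta_1W(p)/\sigma$ is within $1/24$ of an integer. By Step 2, the first condition fails at no more than $CM/\sigma\le C\varepsilon\sigma^{-2}$ points. By \eqref{small}, the second fails at no more than $C\varepsilon\sigma^{-2}$ points.

\step{Step 6: Conclusion.} The set $\Gamma'$ has at least $\sigma^{-2}/8$ points. For $\varepsilon$ small, there is therefore a point $p\in\Gamma'$ satisfying \eqref{mixed} such that both $p$ and $p+\sigma e_2$ are good. By Step 5, $\delta_1\delta_2W(p)/\sigma$ is within $1/12$ of an integer. On the other hand,
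\[
\frac{\delta_1\delta_2W(p)}\sigma=\ell\sigma+\frac{\delta_1\delta_2Z(p)}\sigma\in\Big(\frac16,\frac56\Big).
\]
This is a contradiction. \qed

\section{The junction and application to traffic flow}\label{s:junction}

A junction is not translation invariant, so the exchange of infima and suprema used in Section \ref{s:upper} is not available. We use instead that Scheme III splits every $H_\alpha$ in the same way, as $(\theta+\id)\circ H_\alpha-\theta\circ H_\alpha$. The corresponding kernels obey an exact composition rule.

\subsection{Properties of the kernels}

Call $\Theta\in C^2(\R)$ \emph{admissible} if $\Theta'>0$ and $\inf(\Theta\circ H_\alpha)''>0$ for all $\alpha$. Sums of admissible functions are admissible. By \eqref{theta}, $\Theta_0+s\,\id$ is admissible for $0\le s\le\tau$.

For admissible $\Theta$, the maxima \eqref{kernel} are finite and convex in $(a,b)\in\R^2$. Also $D^\alpha_\Theta\ge D^0_\Theta$ when $ab=0$ and $a,b\ge0$. Hence $D_\Theta$ is locally Lipschitz on $J\times J$.

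Let $\gamma$ be a piecewise monotone path in $J$, of length $|\gamma|$. Put $A_\gamma=A$ if $\gamma$ meets $0$, and $A_\gamma=A_\alpha$ if it stays in $J_\alpha^*$. For $\lambda\ge A_\gamma$, define $d_\lambda(\gamma)$ by summing over the monotone pieces. An outward piece of length $l$ in $J_\alpha$ contributes $l\pi_\alpha^+(\lambda)$, and an inward one contributes $-l\pi_\alpha^-(\lambda)$. Set
\[
\Phi_\Theta(\gamma)=\max_{\lambda\ge A_\gamma}\{d_\lambda(\gamma)-\Theta(\lambda)\}.
\]
Since $\pi_\alpha^+\ge\pi_\alpha^-$, removing a back and forth portion does not increase $d_\lambda$. So the minimum of $\Phi_\Theta$ over paths from $y$ to $x$ is attained on one of two \emph{routes}: the one through $0$, or the straight one inside an open branch. These give the two expressions \eqref{kernel}. Thus $D_\Theta(y,x)=\min_\gamma\Phi_\Theta(\gamma)$.

\begin{lem}[\textbf{Composition rule}]\label{lem:comp}
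Let $\Theta$ and $\Xi$ be admissible.
\begin{enumerate}
\item[(i)] $D_{\Theta+\Xi}(y,x)\le D_\Theta(y,z)+D_\Xi(z,x)$ for all $x,y,z\in J$.
\item[(ii)] Every route $\gamma$ can be cut into consecutive paths $\gamma_1,\gamma_2$ with $\Phi_{\Theta+\Xi}(\gamma)=\Phi_\Theta(\gamma_1)+\Phi_\Xi(\gamma_2)$.
\item[(iii)] For a route $\gamma$, the maximizer $\bar\lambda$ in $\Phi_\Theta(\gamma)$ is unique. If $\gamma$ goes from $y\in J_\beta$ to $0$ and $\bar\lambda>A$, then $y\ne0$ and $\bar\lambda$ is also the maximizer over $\lambda\ge A_\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Under concatenation of paths, $d_\lambda$ is additive and $A_\gamma$ is the larger of the two values. This gives (i).

\step{Step 1: Trajectories.} A \emph{trajectory of level $\bar\lambda$} is a path run in the following way. A piece in $J_\alpha$ is run at the velocity $H_\alpha'(\bar p)$, where $\bar p=\pi_\alpha^+(\bar\lambda)$ for an outward piece and $\bar p=\pi_\alpha^-(\bar\lambda)$ for an inward one. The trajectory may also wait at $0$ if $\bar\lambda=A$, and at a point of $J_\alpha^*$ if $\bar\lambda=A_\alpha$.

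Let $\gamma$ be a route and $\bar\lambda$ a maximizer in $\Phi_\Theta(\gamma)$. The right derivative of $d_\lambda(\gamma)$ at $\bar\lambda$ is the total travel time of its pieces at level $\bar\lambda$. By maximality this time is at most $\Theta'(\bar\lambda)$, with equality if $\bar\lambda>A_\gamma$. Adding a waiting time if necessary, we can run $\gamma$ as a trajectory of level $\bar\lambda$ and duration exactly $\Theta'(\bar\lambda)$.

\step{Step 2: The converse.} Let $\gamma$ be a trajectory of level $\bar\lambda$ and duration $\Theta'(\bar\lambda)$, and let $\lambda\ge A_\gamma$ with $\lambda\ne\bar\lambda$. A moving piece of duration $t>0$ contributes $tH_\alpha'(\bar p)(p-\bar p)$ to $d_\lambda(\gamma)-d_{\bar\lambda}(\gamma)$, where $p=\pi_\alpha^\pm(\lambda)$. By strict convexity of $\Theta\circ H_\alpha$, this contribution is smaller than
\[
t\,\frac{\Theta(\lambda)-\Theta(\bar\lambda)}{\Theta'(\bar\lambda)} .
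\]
A waiting piece contributes $0$. It obeys the same bound, because then $\lambda>\bar\lambda$. Summing over the pieces, we find that $\bar\lambda$ is the unique maximizer in $\Phi_\Theta(\gamma)$. If $\gamma$ lies in $J_\beta$ and does not wait, the argument applies to all $\lambda\ge A_\beta$.

\step{Step 3: Conclusion.} Steps 1 and 2 give (iii). For (ii), apply Step 1 to $\Theta+\Xi$ and cut the trajectory at time $\Theta'(\bar\lambda)$. By Step 2, $\bar\lambda$ is the maximizer both in $\Phi_\Theta(\gamma_1)$ and in $\Phi_\Xi(\gamma_2)$.
\end{proof}

\begin{lem}[\textbf{Kernels as barriers}]\label{lem:visc}
Fix $y\in J$. On $(0,\tau)\times J$, the function $w(s,x)=D_{\Theta_0+s\,\id}(y,x)$ is a supersolution of the equations in \eqref{HJJ}, and $\chi(s,x)=-D_{\Theta_0+(\tau-s)\id}(x,y)$ is a subsolution.
\end{lem}

\begin{proof}
Write $x=ae_\alpha$. Each expression in \eqref{kernel} is a maximum of functions affine in $(s,a)$. For $a\ge0$ the maximizer is unique, by Lemma \ref{lem:comp}(iii) or by strict convexity. So each expression is differentiable, and its derivatives are those of the maximizing affine function.

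\step{Case 1: $a>0$.} A test function touching $w$ from below also touches from below the expression that realizes the minimum. Its gradient is therefore $(-\bar\lambda,\bar p)$ with $H_\alpha(\bar p)=\bar\lambda$, and the equation holds. The same argument applies to a test function touching $\chi$ from above.

\step{Case 2: $\varphi$ touches $w$ from below at $x=0$.} Let $\bar\lambda$ be the maximizer in $D^0$, so that $\varphi_s=-\bar\lambda$. If $\bar\lambda=A$, the supersolution inequality is immediate. Otherwise $y\in J_\beta^*$ for some $\beta$. By Lemma \ref{lem:comp}(iii), $D^\beta$ coincides with $w$ at $a=0$ and has slope $\pi_\beta^-(\bar\lambda)$ there. Since $w\le D^\beta$ on $J_\beta$, we get $\varphi_x^\beta\le\pi_\beta^-(\bar\lambda)$. Hence $H_\beta^-(\varphi_x^\beta)\ge\bar\lambda$.

\step{Case 3: $\varphi$ touches $\chi$ from above at $x=0$.} Again $\varphi_s=-\bar\lambda$ with $\bar\lambda\ge A$. On every branch we have $\chi\ge-D^0$, with equality at $a=0$, and $-D^0$ has slope $\pi_\alpha^-(\bar\lambda)$ there. Hence $\varphi_x^\alpha\ge\pi_\alpha^-(\bar\lambda)$, and $H_\alpha^-(\varphi_x^\alpha)\le\bar\lambda$ for all $\alpha$.
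\end{proof}

\subsection{Proof of Theorem \ref{th:junction}}

We use the comparison principle of \cite{IM} in the following form. Let $v_1$ be a subsolution and $v_2$ a supersolution of the equations in \eqref{HJJ}, with $v_1$ and $-v_2$ bounded above by $C(1+\mathrm{dist}(0,x))$. If $v_1(0,\cdot)\le\phi\le v_2(0,\cdot)$ for some uniformly continuous $\phi$, then $v_1\le v_2$.

Let $\Theta_2=\Theta_0+\Theta_1$ and $D_2=D_{\Theta_2}$. For $i=0,1,2$ define
\[
P_i\phi(x)=\min_{y\in J}\{\phi(y)+D_i(y,x)\},\qquad Q_i\phi(y)=\max_{x\in J}\{\phi(x)-D_i(y,x)\}.
\]
We shall apply Lemma \ref{lem:bar} with $\overline w^n=P_0u^n$ and $\underline w^n=Q_1u^n$.

\step{Step 1: Localization.} For every route $\gamma$ and every $x\in J$, we have
\[
\Phi_{\Theta_i}(\gamma)\ge(L+1)|\gamma|-\Theta_i(\lambda_1),\qquad D_i(x,x)\le-\Theta_i(A_*).
\]
So $P_i$ and $Q_i$ change an $L$-Lipschitz function by at most $C\tau$, and their optimal routes have length at most $R\tau$. Also $P^hu^n\ge P_1u^n$ and $Q^hu^n(y)\ge u^n(y)-D_0(y,y)$. This proves \eqref{bar1}.

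\step{Step 2: The exact evolution.} Fix $y\in J$ and let $w,\chi$ be as in Lemma \ref{lem:visc}. By definition, $\chi(0,\cdot)+P_1u^n(y)\le u^n\le w(0,\cdot)+Q_0u^n(y)$. The comparison principle carries these inequalities from time $0$ to time $\tau$. This gives
\begin{equation}\label{evol}
P_1u^n\le P_0u^{n+1},\qquad Q_0u^n\ge Q_1u^{n+1}.
\end{equation}

\step{Step 3: Rounding to the grid.} Let $\gamma$ be a route from $y$ to $x$ with $|\gamma|\le R\tau$ and $\Phi_{\Theta_2}(\gamma)=D_2(y,x)$. Cut it as in Lemma \ref{lem:comp}(ii), with $\Theta=\Theta_0$ and $\Xi=\Theta_1$. Let $z$ be the cutting point and $z'$ a grid point nearest to $z$. We claim that
\begin{equation}\label{round}
D_0(y,z')+D_1(z',x)\le D_2(y,x)+C\tau^2 .
\end{equation}
The inequality holds at $z$ with $C=0$.

Suppose first that $\mathrm{dist}(0,z)\le(R+1)\tau$. Then $\mathrm{dist}(z,z')\le\tau^2$. We have $D_i(y,x)=\tau D_{\Theta_i/\tau}(y/\tau,x/\tau)$, and $\Theta_i/\tau$ does not depend on $\tau$. So the $D_i$ are Lipschitz, uniformly in $\tau$, within distance $(2R+2)\tau$ of $0$. This gives \eqref{round}.

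Otherwise $\gamma$ is a straight route in some $J_\alpha^*$, and $z'\in J_\alpha^*$. The function $D_0^\alpha(y,\cdot)+D_1^\alpha(\cdot,x)$ is bounded below on $\R$ by $D_2^\alpha(y,x)=D_2(y,x)$, with equality at $z$. By \eqref{theta}, its second derivative is at most $2/\tau$. Its value at $z'$ is thus at most $D_2(y,x)+h^2/\tau$, and $h^2/\tau=\tau^2$. The claim is proved.

The point $z'$ lies within distance $(R+1)\tau$ of $x$ and of $y$. Applying \eqref{round} to the optimal routes of Step 1, we get on the grid
\begin{equation}\label{round2}
P^hP_0u^n\le P_2u^n+C\tau^2,\qquad Q^hQ_1u^n\ge Q_2u^n-C\tau^2 .
\end{equation}

\step{Step 4: Conclusion.} By Lemma \ref{lem:comp}(i), $D_2(y,x)\le D_1(y,z)+D_0(z,x)$ for all $x,y,z$. Hence $Q_0P_2\le P_1$ and $P_1Q_2\ge Q_0$. On the grid we also have $Q^h\le Q_0$ and $P^h\ge P_1$. Combining these facts with \eqref{round2} and \eqref{evol}, we obtain
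\begin{align*}
Q^hP^h\overline w^n&\le Q_0P_2u^n+C\tau^2\le P_1u^n+C\tau^2\le\overline w^{n+1}+C\tau^2,\\
P^hQ^h\underline w^n&\ge P_1Q_2u^n-C\tau^2\ge Q_0u^n-C\tau^2\ge\underline w^{n+1}-C\tau^2 .
\end{align*}
Lemma \ref{lem:bar} with $\eta=C\tau^2$ bounds the error by $C\tau=Ch^{2/3}$. \qed

\subsection{Application to traffic flow}

In the model of \cite{IMZ,CLM}, the density $\rho^\alpha$ on road $\alpha$ obeys the Lighthill-Whitham-Richards equation with a fundamental diagram $f^\alpha$. This road carries a fixed share $\gamma^\alpha>0$ of the flow through the junction. The vehicle label $u$ solves \eqref{HJJ} with
\[
H_\alpha(p)=-\frac1{\gamma^\alpha}f^\alpha(\pm\gamma^\alpha p),\qquad\rho^\alpha=\pm\gamma^\alpha u_x^\alpha ,
\]
where the sign is $+$ on incoming roads and $-$ on outgoing ones. The number $-A$ is the capacity of the junction.

Assume that each $f^\alpha$ is $C^2$ on the interval of densities and has a single critical point there, which is a non-degenerate maximum. After a suitable extension outside this interval, (A3) holds. Concavity of $f^\alpha$ is not needed. By Theorem \ref{th:junction}, Scheme III computes the number of vehicles between any two nodes of a road, and the cumulative flow through the junction, with error $O(h^{2/3})$ for arbitrary initial densities in that interval. An accuracy $\delta$ costs $O(\delta^{-3})$ operations. For the scheme of \cite{CLM}, the rates $1/2$ and $2/5$ of \cite{GK} correspond to $O(\delta^{-4})$ and $O(\delta^{-5})$ operations.

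\end{document}
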